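# Cancellation and Unique Factorization of Homotopy Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite connected complex $X$ with non-zero Euler characteristic is, up to homotopy, a product of indecomposable spaces in exactly one way, and that $X\times A\simeq X\times B$ implies $A\simeq B$. The fundamental group is arbitrary. For a simply connected finite complex it is enough that the rationalization have no sphere as a factor, and there is a dual theorem for wedges. After localization at a prime or at zero, every simply connected finite complex decomposes uniquely, both as a product and as a wedge. This removes the $H$-space hypothesis from a theorem of Wilkerson and the positive weight hypothesis from theorems of Body–Douglas and Douglas–Renner. As an application, a product of simply connected inflexible manifolds is inflexible.

## Introduction

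One of the first questions about a homotopy type is whether it breaks up into indecomposable pieces, and whether the pieces are unique. In general they are not. Hilton and Roitberg found a closed manifold $E\not\simeq Sp(2)$ with $E\times S^3\simeq Sp(2)\times S^3$ [H-R]. Further examples were given by Sieradski [Si] and, for wedges, by Hilton [Hi].

The general positive results known to us assume a large supply of self-maps. Freyd treated stable homotopy [Fr]. Wilkerson proved uniqueness for $p$-local finite $H$-spaces and co-$H$-spaces [Wi], and Gray for $p$-complete ones of finite type [Gr]. For rational spaces, uniqueness was proved by Body and Douglas [B-D] and by Douglas and Renner [D-R] for minimal models with positive weights. Arkowitz and Lupton proved the Copeland–Shar conjecture on homotopy sets under this same weight hypothesis. They also showed how scarce self-maps can be without it: there are rational spaces with exactly two homotopy classes of self-maps [A-L, §5].

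In this paper we remove these hypotheses, and we obtain uniqueness without localizing. Our main result (Theorem 4.4) says that unique factorization and cancellation hold for every finite complex whose rational cohomology has no exterior algebra as a tensor factor. This includes all finite complexes with non-zero Euler characteristic. A simply connected finite complex need only have no sphere as a factor of its rationalization. Thus the sphere in the example of Hilton and Roitberg is no accident: if $X\times Z\simeq Y\times Z$ and $X\not\simeq Y$, for simply connected finite complexes, then each of $X$, $Y$ and $Z$ has a rational sphere factor. For $p$-local and rational finite complexes we prove uniqueness with no condition beyond simple connectivity (Theorems 3.3 and 3.4).

The method rests on the observation that two factorizations of a space already supply enough self-maps. They give each factor $X$ a map $\mu\colon X\times X\to X$ which is the identity on the diagonal. Using $\mu$, we split $X$ along the Fitting decomposition of a restriction of $\mu$ to an axis. The part on which both restrictions are invertible is an $H$-space, and this is where spheres enter. The formal part of the argument follows the classical proof of the Krull–Schmidt theorem. Idempotent operations of this kind are familiar from the refinement theory of algebraic structures [C-J-T], and the use of telescopes and limits of powers of a self-map goes back to [Wi] and [A-K].

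The paper is organized as follows. Section 1 fixes conventions. In Section 2 we introduce idempotent multiplications and reduce uniqueness to a property of them. Section 3 treats rational and $p$-local spaces. It follows that non-cancellation among simply connected finite complexes can occur only within a genus (Corollary 3.5). The integral theorems, for products and for wedges, are proved in Section 4.

In Section 5 we consider inflexible manifolds, the first simply connected examples of which come from [A-L]. Crowley and Löh left open whether products of such manifolds are inflexible [C-L, §1], and we show that they are (Theorem 5.2). Section 6 contains examples.

## §1 Preliminaries

All spaces are connected, based and of the homotopy type of a CW-complex. Maps and homotopies are based. We write $\operatorname{Tel}(f)$ for the mapping telescope of a self-map $f$. Its homotopy and homology groups are the direct limits under $f$.

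Let $R$ be $\mathbb Z$, $\mathbb Z_{(p)}$ or $\mathbb Q$. An *$R$-space* is a simply connected space whose reduced integral homology groups, or equivalently homotopy groups, are finitely generated $R$-modules. It is *finite* if only finitely many homology groups are non-zero, and it is then the localization of a finite complex. Retracts of (finite) $R$-spaces are (finite) $R$-spaces.

Several arguments have a *product case* and a *wedge case*. In the wedge case all spaces are simply connected. We write $h_*$ for $\pi_*$ in the product case and for $\widetilde H_*(-;\mathbb Z)$ in the wedge case. In either case $h_*$ detects equivalences. A space is *indecomposable* if it is neither contractible nor equivalent to a product (respectively, wedge) of two non-contractible spaces.

We use the following standard facts.

* **(S1)** A $\mathbb Q$-space which is an $H$-space is a product of Eilenberg–MacLane spaces. One which is a co-$H$-space is a wedge of rational spheres [F-H-T].
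* **(S2)** (Hopf, Borel; see [Ha, §3.C].) Let $B$ be a finite-dimensional, connected, graded commutative Hopf algebra, not assumed coassociative. Over $\mathbb Q$, it is an exterior algebra on generators of odd degree. Over $\mathbb F_p$, it is a tensor product of algebras $\mathbb F_p[x]/(x^h)$ with $h>1$, where $h$ is even if $|x|$ is odd.
* **(S3)** If $K$ is a finite complex, then any map $K\to S^n_{\mathbb Q}$ comes from a map $K\to S^n$, up to a self-equivalence of $S^n_{\mathbb Q}$. Indeed, $S^n_{\mathbb Q}$ is a telescope of spheres and $K$ is compact.

A *Fitting decomposition* for an endomorphism $f$ of a module $G$ is an $f$-invariant splitting $G=I\oplus N$ with $f$ invertible on $I$ and nilpotent on $N$.

**1.1 Lemma.** *An endomorphism $f$ of a finitely generated $R$-module $G$ has a Fitting decomposition in each of the following cases:*

1. *$R=\mathbb Q$;*
2. *the eigenvalues of $f$ on $G\otimes\mathbb Q$ lie in $\{0,1\}$;*
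3. *the direct limit of $G$ under $f$ is finitely generated.*

*Proof.* Choose $k$ with $N=\ker f^k=\ker f^{k+1}$. Then $f$ is injective on $G/N$. It suffices to show that it is surjective there, for then $G=f^k(G)\oplus N$. This is clear in case (1). In case (2), $f$ is bijective on the finite torsion submodule of $G/N$ and has determinant $1$ on the free quotient. In case (3), the direct limit is the union of the increasing chain $f^{-j}(G/N)$, which must stabilize. □

Call a space *bounded* if there is a bound on the number of non-contractible factors (respectively, summands) in its decompositions. A bounded space $Z$ is a finite product of indecomposable spaces, and its factors are bounded. Moreover $Z\simeq Y\times Z$ forces $Y$ to be contractible. The same holds for wedges.

**1.2 Lemma.** *An $R$-space with finitely many non-zero homology groups, or finitely many non-zero homotopy groups, is bounded in both cases. A finitely dominated space is bounded in the product case.*

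*Proof.* The direct sum of the reduced homology groups of the pieces is a direct summand of the reduced homology of the space, and likewise for homotopy groups. This gives the first assertion. It also bounds the number of simply connected factors of a finitely dominated space $X$.

Let $Y$ be a factor of $X$ with $\pi=\pi_1(Y)\ne1$. Then $Y$ is finitely dominated. We claim that $H_n(Y;L)\neq0$ for some $n>0$ and some $\mathbb Q\pi$-module $L$.

If $\pi$ is infinite, the finitely presented $\mathbb Q\pi$-module $\mathbb Q$ is not projective, hence not flat. So $H_1(Y;L)=\operatorname{Tor}_1^{\mathbb Q\pi}(\mathbb Q,L)\neq0$ for some $L$. If $\pi$ is finite, then $|\pi|$ divides the rank of every finitely generated projective $\mathbb Z\pi$-module [Sw]. So the universal cover of $Y$ does not have Euler characteristic $1$, and we take $L=\mathbb Q\pi$.

By the Künneth theorem, the number of such factors is at most the dimension of a finite complex dominating $X$. □

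## §2 Idempotent Multiplications

**2.1 Definition.** An *idempotent multiplication* on $X$ is a map $\mu\colon X\times X\to X$ whose composite with the diagonal is homotopic to the identity. Its *axes* are the self-maps $a=\mu(-,*)$ and $b=\mu(*,-)$. An *idempotent comultiplication* is a map $X\to X\vee X$ whose composite with the folding map is homotopic to the identity. Its axes are its composites with the two projections.

We use the same letter for a map and the homomorphism it induces. If $X$ is simply connected, then $a+b=1$ on $h_*(X)$.

An idempotent multiplication can be iterated. Put $\mu_1=\mu$ and
$$\mu_{m+1}=\mu\circ(\mu_m\times\mu_m)\colon X^{2^{m+1}}\to X .$$
The coordinates of $X^{2^m}$ are indexed by the words $w$ of length $m$ in $a$ and $b$, and the restriction of $\mu_m$ to the coordinate $w$ is the composite $w$.

Substituting one variable in the coordinate $w$ and a second variable in all the others gives an idempotent multiplication with first axis $w$. Substituting a self-map $f_w$ in each coordinate gives a self-map of $X$. For simply connected $X$, it induces $\sum_w wf_w$ on $\pi_*(X)$. The dual constructions apply to comultiplications, the last one inducing $\sum_w f_ww$ on homology.

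**2.2 Example.** Let $\phi\colon X\times A\to B\times C$ be an equivalence with inverse $\psi$. Then
$$\mu(x,x')=\operatorname{pr}_X\psi\big(\operatorname{pr}_B\phi(x,*),\ \operatorname{pr}_C\phi(x',*)\big)$$
is an idempotent multiplication on $X$. Its axes are the composites $X\to B\to X$ and $X\to C\to X$ of components of $\phi$ and $\psi$. Dually, an equivalence $X\vee A\to B\vee C$ gives an idempotent comultiplication.

**2.3 Definition.** A non-contractible space is *strongly indecomposable* if, for each idempotent multiplication on it, one of the axes is an equivalence. In the wedge case we use comultiplications.

Taking $A$ to be a point in 2.2 shows that such a space is indecomposable. The next lemma requires no finiteness assumption.

**2.4 Lemma.** *Let $X$ be strongly indecomposable and let $X\times A\simeq B\times C$. After possibly interchanging $B$ and $C$, there is a space $B'$ with*
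$$B\simeq X\times B'\qquad\text{and}\qquad A\simeq B'\times C .$$
*The same holds for wedges.*

*Proof.* Use the notation of 2.2, and let $i\colon X\to B$ and $r\colon B\to X$ be the components of $\phi$ and $\psi$. We may assume that $ri$ is an equivalence.

Let $j\colon B'\to B$ be the homotopy fibre of $r$. Then $B'$ is connected, $\pi_n(B')=\ker r$, and $\pi_n(B)$ is the semidirect product of $\ker r$ and $i\pi_n(X)$. Consider
$$X\times B'\to B,\qquad (x,y)\mapsto \operatorname{pr}_B\phi\big(x,\operatorname{pr}_A\psi(jy,*)\big).$$
On $\pi_n(X)$ it induces $i$. For $y\in\ker r$, the element $\psi(y,1)$ has trivial $X$-component, so the map induces the inclusion on $\ker r$. Hence it is an equivalence.

Now $A$ is the homotopy fibre of $\rho=\operatorname{pr}_X\psi\colon X\times B'\times C\simeq B\times C\to X$, and $\rho$ restricts to $ri$ on $X$. Therefore $(\rho,\operatorname{pr}_{B'\times C})$ is a self-equivalence of $X\times B'\times C$. It identifies $\rho$ with the projection to $X$, so $A\simeq B'\times C$.

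In the wedge case let $q\colon B\to B'$ be the cofibre of $i$. Form the composite $B\to X\vee A\to X\vee B'$, where the second map is the identity on $X$ and is $A\to B\to B'$ on $A$. On homology it sends $y$ to $(ry,\,q(y-iry))=(ry,qy)$, so it is an equivalence. Finally, $A$ is the cofibre of $X\to B\vee C\simeq X\vee B'\vee C$, whose $X$-component is $ri$. Thus $B'\vee C\to A$ is a homology isomorphism. □

**2.5 Proposition.** *Let $X\simeq X_1\times\cdots\times X_r$, with each $X_i$ strongly indecomposable.*

1. *Every decomposition of $X$ into indecomposable factors agrees with this one, up to order and equivalence of the factors.*
2. *If $X\times A\simeq X\times B$, then $A\simeq B$.*
3. *If $X\times Z\simeq Y\times Z$ and $Z$ is bounded, then $X\simeq Y$.*
4. *If $X^n\simeq Y^n$ for some $n\ge1$, then $X\simeq Y$.*

*The same holds for wedges.*

*Proof.* Write $X_J=\prod_{i\in J}X_i$. If $X\times A\simeq B\times C$, then repeated use of Lemma 2.4 gives a partition $J\sqcup J'$ of $\{1,\dots,r\}$ and spaces $B'$, $C'$ with
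$$B\simeq X_J\times B',\qquad C\simeq X_{J'}\times C',\qquad A\simeq B'\times C'. \tag{$*$}$$
When $A$ is a point, this says that any two complementary factors of $X$ have the form $X_J$ and $X_{J'}$. Statement (1) follows by induction. For (4), $Y$ is a factor of $X^n$ and hence a product of copies of the $X_i$. The multiplicities are determined by (1).

For (2) we may assume $r=1$. Lemma 2.4 leaves two possibilities. One is that $X\simeq X\times B'$ and $A\simeq B'\times B$, and then $B'$ is contractible. The other is that both $A$ and $B$ are equivalent to $X\times B'$.

For (3), write $Z\simeq Z_1\times Z_2$, where $Z_1$ is a product of as many copies of the $X_i$ as possible. Then no $X_i$ is a factor of $Z_2$. By (2), $X\times Z_2\simeq Y\times Z_2$. In $(*)$ with $B=Y$ and $A=C=Z_2$, the set $J'$ is empty. So $Y\simeq X\times B'$ and $Z_2\simeq B'\times Z_2$. Since $Z_2$ is bounded, $B'$ is contractible. □

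It remains to show that indecomposable spaces are strongly indecomposable. We do this in the next two sections.

## §3 Rational and $p$-Local Spaces

Throughout this section we treat the product and wedge cases together. We let $X$ be an $R$-space with an idempotent (co)multiplication $\mu$, whose axes are $a$ and $b$.

**3.1 Lemma.** *Let $f$ be a self-map of $X$ with a Fitting decomposition $h_n(X)=I_n\oplus N_n$ for each $n$. Suppose either that $a=f$ on $h_*(X)$, or that $R=\mathbb Z_{(p)}$ and $a\equiv f$ modulo $p$ on $h_*(X)$. Then*
$$X\simeq X'\times X''\quad(\text{respectively } X\simeq X'\vee X''),\qquad h_*(X')\cong I_*,\quad h_*(X'')\cong N_* .$$
*There are maps $i\colon X'\to X$ and $r\colon X\to X'$ inducing the inclusion of $I_*$ and the projection along $N_*$.*

*Proof.* The simply connected space $\operatorname{Tel}(f)$ has $h_*\cong I_*$, so it is an $R$-space. By Lemma 1.1(3), $f$ has a Fitting decomposition on each homotopy group, also in the wedge case.

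Let $X'$ be the homotopy inverse limit of $X\xleftarrow{f}X\xleftarrow{f}\cdots$, and let $i\colon X'\to X$ be the projection. The towers of homotopy groups are Mittag-Leffler, so $\pi_*(X')$ is the part of $\pi_*(X)$ on which $f$ is invertible. Hence $X'\to X\to\operatorname{Tel}(f)$ is an equivalence, and we obtain a retraction $r$. Since $i$ factors through every power of $f$, its image in $h_*(X)$ lies in $I_*$. So $i$ and $r$ induce the stated maps.

In the product case let $j\colon X''\to X$ be the homotopy fibre of $r$. The map $\mu\circ(i\times j)$ induces
$$I_n\oplus N_n\to h_n(X),\qquad (u,v)\mapsto au+(1-a)v .$$
In the wedge case let $q\colon X\to X''$ be the cofibre of $i$. The map $(r\vee q)\circ\mu$ induces $u\mapsto(rau,\,q(1-a)u)$.

With $f$ in place of $a$, each of these is an automorphism of $I_n\oplus N_n$. If $a\equiv f$ modulo $p$, each is surjective by Nakayama's lemma, and therefore bijective. □

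**3.2 Proposition.** *Let $R=\mathbb Q$, and let $h_*(X)=W\oplus W'$ be the Fitting decomposition for $ab$, with $ab$ invertible on $W$. Then $X$ has a factor (respectively, summand) $M$ with $h_*(M)=W$, and the retraction onto $M$ kills $W'$. The space $M$ is a product of Eilenberg–MacLane spaces (respectively, a wedge of rational spheres). If $X$ is finite, then in the product case $M$ is a finite product of odd rational spheres.*

*Proof.* There is an idempotent (co)multiplication with first axis $ab$. Apply Lemma 3.1 to it, with $f=ab$, and put $M=X'$.

On $h_*(X)$ we have $ab=a(1-a)$, so $a$ and $b$ preserve $W$ and are invertible on it. Hence $r\mu(i\times i)$, or dually $(r\vee r)\mu i$, restricts to an equivalence on each axis. Composing with the inverses of these equivalences makes $M$ an $H$-space or a co-$H$-space. Now use (S1). □

Note that $W=0$ precisely when all eigenvalues of $a$ on $h_*(X)$ lie in $\{0,1\}$.

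**3.3 Theorem.** *Every indecomposable $\mathbb Q$-space is strongly indecomposable. Hence the conclusions of Proposition 2.5 hold, for products and for wedges, for every $\mathbb Q$-space with finite-dimensional homology or finite-dimensional homotopy.*

*Proof.* Apply Lemma 3.1 with $f=a$. If $X$ is indecomposable, then $N_*=0$ or $I_*=0$. In the first case $a$ is an equivalence, and in the second $b=1-a$ is one. The last assertion follows from Lemma 1.2. □

In terms of models, a simply connected minimal algebra with finitely many generators, or with finite-dimensional cohomology, is uniquely a tensor product of indecomposable minimal algebras. No weights are needed.

Over $\mathbb Z_{(p)}$ the map $a$ need not have a Fitting decomposition. We replace it by a map which has one.

**3.4 Theorem.** *Every indecomposable finite $\mathbb Z_{(p)}$-space is strongly indecomposable. Hence the conclusions of Proposition 2.5 hold, for products and for wedges, for every finite $\mathbb Z_{(p)}$-space.*

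*Proof.* Suppose that neither $a$ nor $b$ is an equivalence. We show that $X$ decomposes.

Let the homology of $X$ vanish above degree $d$, and put $V=\bigoplus_{n\le d+1}h_n(X)$. A self-map which is bijective on $V/pV$ is bijective on $V$, and hence is an equivalence. So $a$ has both $0$ and $1$ as eigenvalues on $V/pV$.

Apply Proposition 3.2 to $X_{\mathbb Q}$. This gives $W\subseteq V\otimes\mathbb Q$, and $M$ is a product or wedge of rational spheres of dimensions $k_1,\dots,k_s$. By (S3) there are maps $u_i\colon X\to S^{k_i}_{(p)}$ whose rationalizations are non-zero multiples of the projections $X_{\mathbb Q}\to M\to S^{k_i}_{\mathbb Q}$.

Let $\alpha_i$ range over the elements of $\pi_{k_i}(X)$ whose images in $h_{k_i}(X)\otimes\mathbb Q$ lie in $W$. Consider the endomorphisms
$$\theta=\sum_{i=1}^s\alpha_iu_i$$
of $h_*(X)$. Rationally, each $\theta$ kills $W'$ and preserves $W$. Their restrictions to $W$ form a $\mathbb Z_{(p)}$-lattice $L$ spanning the space $\operatorname{End}(W)$ of degree-preserving endomorphisms.

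Put $m=ps+1$ and $w=a^{m-1}b$. Of the words of length $m$, exactly $m$ contain $b$ once, and each of these induces $w$ on $h_*(X)$. For $t\ge m$, make the following substitution in $\mu_m$:

* put $a^{t-m}$ in the coordinate $a^m$;
* for each $i$, put $\alpha_iu_i$ in $p$ of the coordinates containing $b$ once;
* put the constant map in all other coordinates.

The result is a self-map $f$ which induces
$$f=a^t+p\,w\theta\qquad(\text{respectively } f=a^t+p\,\theta w)$$
on $h_*(X)$. Since $w$ is invertible on $W$, the sets $pwL$ and $pLw$ are $p$-adic neighbourhoods of $0$ in $\operatorname{End}(W)$. They do not depend on $t$.

As $t$ runs through the factorials, $a^t$ converges to an idempotent in the profinite ring $\operatorname{End}(V\otimes\mathbb Z_p)$. This limit restricts to an idempotent of $\operatorname{End}(W)\otimes\mathbb Q_p$. Every such idempotent is conjugate to a rational one, and so is a limit of rational idempotents. We may therefore choose $t$, and then $\theta$, so that $f$ is idempotent on $W$.

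On $W'$ we have $f=a^t$, with eigenvalues in $\{0,1\}$. By Lemma 1.1(2), $f$ has a Fitting decomposition on every $h_n(X)$. Moreover $f\equiv a^t$ modulo $p$, and $a^t$ is the first axis of an idempotent (co)multiplication. So Lemma 3.1 decomposes $X$. Neither piece is contractible, because $f$ has both $0$ and $1$ as eigenvalues on $V/pV$. □

Two simply connected finite complexes have the same *genus* if their localizations at every prime are equivalent. Localization commutes with finite products and wedges, so we obtain the following.

**3.5 Corollary.** *Let $X$, $Y$ and $Z$ be simply connected finite complexes and let $n\ge1$. Each of the conditions*
$$X\times Z\simeq Y\times Z,\qquad X^n\simeq Y^n,\qquad X\vee Z\simeq Y\vee Z,\qquad \textstyle\bigvee_nX\simeq\bigvee_nY$$
*implies that $X$ and $Y$ have the same genus.*

This may be compared with Lovász's cancellation theorem for finite structures [Lo], which is proved by counting homomorphisms.

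## §4 Integral Unique Factorization

We now allow arbitrary fundamental groups.

**4.1 Definition.** A finitely dominated space $X$ is *sphere-free* if at least one of the following holds:

* **(a)** the algebra $H^*(X;\mathbb Q)$ has no tensor factor $\Lambda(x)$ with $|x|$ odd;
* **(b)** $X$ is simply connected and $X_{\mathbb Q}$ has no odd rational sphere as a factor.

If $\chi(X)\ne0$ then (a) holds, since the Euler characteristic is multiplicative. Each of (a) and (b) passes to factors.

**4.2 Lemma.** *Let $X$ be finitely dominated, with an idempotent multiplication $\mu$ having axes $a$ and $b$. Let $A=H^*(X;\mathbb F)$ for a field $\mathbb F$, and let $A=B\oplus N$ be the Fitting decomposition for $c=(ab)^*$. Then $B$ is a Hopf algebra and a tensor factor of $A$.*

*Proof.* For large $k$, the image $B$ of $c^k$ is a subalgebra and the kernel $N$ is an ideal. So the projection $r\colon A\to B$ is an algebra map.

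Write $QA=A^+/(A^+)^2$. Since $B$ is a retract of $A$, the space $QB$ is the part of $QA$ on which $c$ is invertible. For $x\in A^+$ we have
$$\mu^*x\equiv a^*x\otimes1+1\otimes b^*x\pmod{A^+\otimes A^+}.$$
Restricting to the diagonal shows that $a^*+b^*=1$ on $QA$. Hence $a^*$ and $b^*$ preserve $QB$ and are invertible on it.

It follows that $\alpha=ra^*|_B$ and $\beta=rb^*|_B$ are surjective, so they are automorphisms of $B$. The map $(\alpha^{-1}r\otimes\beta^{-1}r)\mu^*|_B$ makes $B$ a Hopf algebra.

Let $q\colon A\to C=A/(B^+)$ be the quotient map, and let $\nu$ be an idempotent multiplication with first axis $ab$. On indecomposables, $(r\otimes q)\nu^*\colon A\to B\otimes C$ induces $x\mapsto(rcx,\,q(1-c)x)$. This is bijective, so $(r\otimes q)\nu^*$ is surjective. On the other hand, lifts of a basis of $C$ generate $A$ as a $B$-module. Thus $\dim A\le\dim B\cdot\dim C$, and the map is an isomorphism. □

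**4.3 Proposition.** *Let $X$ be sphere-free, with an idempotent multiplication having axes $a$ and $b$. Then some power of $ab$ is nullhomotopic, and*
$$X\simeq\operatorname{Tel}(a)\times\operatorname{Tel}(b).$$
*If $\operatorname{Tel}(b)$ is contractible then $a$ is an equivalence, and symmetrically.*

*Proof.* Put $T=\operatorname{Tel}(ab)$. We first show that $T$ is rationally acyclic. In case (a), the algebra $B$ of Lemma 4.2 over $\mathbb Q$ is an exterior algebra by (S2). It is a tensor factor of $H^*(X;\mathbb Q)$, so it is trivial. In case (b), Proposition 3.2 shows that $ab$ is nilpotent on each $\pi_n(X)\otimes\mathbb Q$.

Thus a power of $ab$ maps $\widetilde H_*(X;\mathbb Z)$ into its torsion subgroup. So $\widetilde H_*(T;\mathbb Z)$ is finite, and $H_*(T;\mathbb F_p)$ has Euler characteristic $1$ for every prime $p$.

The Hopf algebra $B$ of Lemma 4.2 over $\mathbb F_p$ has the same dimension in each degree as $H_*(T;\mathbb F_p)$. Each tensor factor $\mathbb F_p[x]/(x^h)$ in (S2) has Euler characteristic $0$ or $h>1$. So $B$ is trivial. As this holds for all $p$, the space $T$ is acyclic.

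Next let $G=\pi_n(X)$, $n\geq1$, written multiplicatively. The multiplication induces a homomorphism $G\times G\to G$. Hence $a(G)$ and $b(G)$ commute elementwise, and
$$u=a(u)\,b(u)\qquad\text{for all }u\in G. \tag{1}$$
Applying $a$ to (1), and comparing with (1) for the element $a(u)$, gives $ab=ba$ on $G$. So the image of $ab$ lies in $a(G)\cap b(G)$, which is abelian.

It follows that $\pi_1(T)$ is abelian. Since $T$ is acyclic, it is therefore simply connected, and so contractible. As $X$ is finitely dominated, a nullhomotopy of $X\to T$ can be taken in a finite stage of the telescope. Hence $(ab)^k$ is nullhomotopic for some $k$.

Put $I=a^k(G)$ and $J=b^k(G)$. These subgroups commute elementwise, $a^k$ kills $J$, and $b^k$ kills $I$. Iterating (1) writes each $u\in G$ as a product of elements $a^ib^j(u)$ with $i+j=2k-1$. In each term $i\ge k$ or $j\ge k$. This has two consequences: $G=IJ$, and an element killed by both $a^k$ and $b^k$ is trivial.

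Therefore $G=I\times J$, the map $a$ is an automorphism of $I$ and is nilpotent on $J$, and $b$ is an automorphism of $J$ and is nilpotent on $I$. So $X\to\operatorname{Tel}(a)\times\operatorname{Tel}(b)$ induces isomorphisms on all homotopy groups. If $\operatorname{Tel}(b)$ is contractible, then $J$ is trivial for every $n$, and $a$ is an equivalence. □

We can now prove our main result.

**4.4 Theorem.** *Let $X$ be a sphere-free, finitely dominated space, for example a finite connected complex with $\chi(X)\neq0$.*

1. *$X$ is equivalent to a finite product of indecomposable spaces, which are unique up to order and equivalence.*
2. *For all spaces $A$ and $B$, if $X\times A\simeq X\times B$ then $A\simeq B$.*
3. *If $X\times Z\simeq Y\times Z$ with $Z$ finitely dominated, then $X\simeq Y$.*
4. *If $X^n\simeq Y^n$ for some $n\ge1$, then $X\simeq Y$.*

*Proof.* By Lemma 1.2, $X$ is a finite product of indecomposable spaces. These are finitely dominated and sphere-free. By Proposition 4.3 they are strongly indecomposable. Apply Proposition 2.5, noting that $Z$ is bounded by Lemma 1.2. □

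The dual theorem is as follows.

**4.5 Theorem.** *Let $X$ be a simply connected finite complex such that $X_{\mathbb Q}$ has no rational sphere as a wedge summand. Then $X$ is uniquely a finite wedge of indecomposable spaces. For simply connected spaces $A$, $B$, $Y$ and a simply connected finite complex $Z$, we have*
$$X\vee A\simeq X\vee B\Rightarrow A\simeq B,\qquad X\vee Z\simeq Y\vee Z\Rightarrow X\simeq Y,\qquad \textstyle\bigvee_nX\simeq\bigvee_nY\Rightarrow X\simeq Y .$$

*Proof.* The hypothesis passes to summands. By Lemma 1.2 and Proposition 2.5, it suffices to show that an indecomposable $X$ of this kind is strongly indecomposable.

Let $a$ and $b$ be the axes of an idempotent comultiplication. By Proposition 3.2, the eigenvalues of $a$ on $\widetilde H_*(X;\mathbb Q)$ lie in $\{0,1\}$. By Lemma 1.1(2), $a$ has a Fitting decomposition on integral homology. Lemma 3.1 with $f=a$ now shows that $a$ is invertible or nilpotent on homology. So $a$ or $b$ is an equivalence. □

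By Poincaré duality, Theorem 4.5 applies to every simply connected closed manifold which is not a rational homology sphere.

## §5 A Question of Crowley–Löh

A closed oriented manifold is *inflexible* if all its self-maps have degree $0$ or $\pm1$. Crowley and Löh showed that certain products of simply connected inflexible manifolds are inflexible, and left the general case open [C-L, §1]. We first relate inflexibility to Definition 4.1.

**5.1 Lemma.** *A simply connected inflexible manifold $M$ satisfies condition 4.1(b).*

*Proof.* Suppose $M_{\mathbb Q}\simeq S^k_{\mathbb Q}\times M'$ with $k$ odd. Addition on $S^k_{\mathbb Q}=K(\mathbb Q,k)$ gives an element of $\pi_k(\operatorname{Map}(M,M_{\mathbb Q}))$, based at the rationalization map. This group is the rationalization of $\pi_k(\operatorname{Map}(M,M),\mathrm{id})$ [H-M-R, Ch. II, §3]. So a non-zero multiple of the element comes from a map $\sigma\colon S^k\times M\to M$ extending the identity.

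By (S3), there is a map $u\colon M\to S^k$ which rationalizes to a non-zero multiple of the projection. Let $u_j$ be $u$ followed by a map of degree $j$. The self-map $\sigma\circ(u_j,\mathrm{id})$ of $M$ rationalizes to $(1+j\lambda)\times\mathrm{id}_{M'}$, for a fixed $\lambda\ne0$. Its degree is $1+j\lambda$, so $M$ is not inflexible. □

**5.2 Theorem.** *If $M$ and $N$ are simply connected inflexible manifolds, then $M\times N$ is inflexible.*

*Proof.* Let $f$ be a self-map of $M\times N$ of non-zero degree. By Poincaré duality it is injective on rational cohomology, so it is a rational equivalence. Write $f_{MM}\colon M\to M$ and $f_{NN}\colon N\to N$ for its diagonal components.

Let $F$ be the automorphism induced by $f$ on the rational homotopy groups in degrees at most $\dim(M\times N)+1$. The Zariski closure of $\{F^k\mid k\ge1\}$ in the general linear group is a closed subsemigroup. It is therefore a subgroup, and contains the identity. Invertibility of the two diagonal blocks is an open condition which holds at the identity, so it holds for some $F^k$. Replacing $f$ by $f^k$, we may assume that $f_{MM}$ and $f_{NN}$ are rational equivalences.

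Now rationalize, and let $g$ be an inverse of $f$. We use a triangular factorization, as in the study of self-equivalences of products in [Pa]. The map $U=(\operatorname{pr}_Mf,\operatorname{pr}_N)$ is an equivalence of degree $\deg f_{MM}$. The equivalence $Ug$ is homotopic to $(\operatorname{pr}_M,\operatorname{pr}_Ng)$. Hence $g_{NN}$ is an equivalence and $\deg(Ug)=\deg g_{NN}$. This gives
$$\deg f=\deg f_{MM}\,/\deg g_{NN}. \tag{2}$$

By Example 2.2, $g_{NN}f_{NN}$ is an axis of an idempotent multiplication on $N_{\mathbb Q}$. By Lemma 5.1 and Proposition 3.2, its eigenvalues on homotopy lie in $\{0,1\}$. It is an equivalence, so it is unipotent on homotopy. It is then unipotent on the minimal model and on cohomology, and so has degree $1$. Thus (2) becomes
$$\deg f=\deg f_{MM}\cdot\deg f_{NN}.$$
Both factors are non-zero degrees of self-maps of inflexible manifolds. So $\deg f=\pm1$. □

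## §6 Examples

**6.1 Example.** The hypothesis of Theorem 4.4 cannot be dropped. The manifold $E$ of [H-R] satisfies $E\times S^3\simeq Sp(2)\times S^3$ and $E\not\simeq Sp(2)$. Here $E$, $Sp(2)$ and $S^3$ all have rational sphere factors, as Theorem 4.4 requires. By contrast, $S^{2n}$, $\mathbb RP^{2n}$, $\mathbb CP^n$ and every closed surface of non-zero Euler characteristic can be cancelled from any homotopy equivalence of products.

**6.2 Example.** Let $n\ge10$ be even, and let $\alpha\in\pi_{n+7}(S^n)\cong\mathbb Z/240$ have order $5$. Put
$$X=S^n\cup_\alpha e^{n+8},\qquad Y=S^n\cup_{2\alpha}e^{n+8}.$$
These spaces have the same genus, but they are not equivalent, since $2\alpha\ne\pm\alpha$.

The self-equivalence of $S^n\vee S^n$ with matrix $\left(\begin{smallmatrix}2&1\\5&3\end{smallmatrix}\right)$ carries $(\alpha,0)$ to $(2\alpha,0)$. Hence $X\vee S^n\simeq Y\vee S^n$. This is an example of Hilton's type [Hi], and it shows that the hypothesis of Theorem 4.5 cannot be dropped.

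On the other hand $\chi(X)=3$. By Theorem 4.4, $X\times Z\not\simeq Y\times Z$ for every finite complex $Z$, and $X^k\not\simeq Y^k$ for every $k\ge1$. So the converse of Corollary 3.5 fails for products.

**6.3 Example.** The minimal algebras of [A-L, Examples 5.2 and 5.3] have exactly two and three homotopy classes of self-maps. They have no positive weights, and they are the models of closed manifolds $M$ and $N$.

Their only idempotent self-maps are zero and the identity, so $M_{\mathbb Q}$ and $N_{\mathbb Q}$ are indecomposable. They are not spheres. Thus $M$ and $N$ are sphere-free, although both have Euler characteristic zero. By Theorem 4.4 they can be cancelled from any product. By Theorem 5.2, every manifold $M^k\times N^l$ is inflexible.

**6.4 Remarks.** For a simply connected finite complex with a rational sphere factor, we have proved cancellation only up to genus. Example 6.1 shows that it can fail on the nose, and Example 6.2 shows that the genus alone does not decide when it fails.

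For finite $H$-spaces, the relation between genus and products with spheres was studied by Mislin [Mi] and Wilkerson [Wi]. Our results suggest the following question in general. If $X$, $Y$ and $Z$ are simply connected finite complexes with $X\times Z\simeq Y\times Z$, is there always a product $S$ of odd spheres with $X\times S\simeq Y\times S$?

## References

[A-K] J. F. Adams and N. J. Kuhn, *Atomic spaces and spectra*, Proc. Edinburgh Math. Soc. 32 (1989).

[A-L] M. Arkowitz and G. Lupton, *Rational obstruction theory and rational homotopy sets*, Math. Z. 235 (2000).

[B-D] R. Body and R. Douglas, *Rational homotopy and unique factorization*, Pacific J. Math. 75 (1978).

[C-J-T] C. C. Chang, B. Jónsson and A. Tarski, *Refinement properties for relational structures*, Fund. Math. 55 (1964).

[C-L] D. Crowley and C. Löh, *Functorial semi-norms on singular homology and (in)flexible manifolds*, Algebr. Geom. Topol. 15 (2015); arXiv:1103.4139.

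[D-R] R. Douglas and L. Renner, *Uniqueness of product and coproduct decompositions in rational homotopy theory*, Trans. Amer. Math. Soc. 264 (1981).

[F-H-T] Y. Félix, S. Halperin and J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[Fr] P. Freyd, *Stable homotopy II*, Proc. Sympos. Pure Math. 17, Amer. Math. Soc., 1970.

[Gr] B. Gray, *On decompositions in homotopy theory*, Trans. Amer. Math. Soc. 358 (2006).

[Ha] A. Hatcher, *Algebraic Topology*, Cambridge University Press, 2002.

[Hi] P. Hilton, *On the Grothendieck group of compact polyhedra*, Fund. Math. 61 (1967).

[H-M-R] P. Hilton, G. Mislin and J. Roitberg, *Localization of Nilpotent Groups and Spaces*, North-Holland, 1975.

[H-R] P. Hilton and J. Roitberg, *On principal $S^3$-bundles over spheres*, Ann. of Math. 90 (1969).

[Lo] L. Lovász, *Operations with structures*, Acta Math. Acad. Sci. Hungar. 18 (1967).

[Mi] G. Mislin, *Cancellation properties of $H$-spaces*, Comment. Math. Helv. 49 (1974).

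[Pa] P. Pavešić, *Self-homotopy equivalences of product spaces*, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999).

[Si] A. Sieradski, *Non-uniqueness of homotopy factorizations into irreducible polyhedra*, Fund. Math. 72 (1971).

[Sw] R. Swan, *Induced representations and projective modules*, Ann. of Math. 71 (1960).

[Wi] C. Wilkerson, *Genus and cancellation*, Topology 14 (1975).
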